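\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thmmain}{Main Theorem}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\Htwo}{\mathbf H^2}
\newcommand{\eps}{\epsilon}
\newcommand{\defi}[1]{\textsf{\textit{#1}}}

\begin{document}
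\title{Cotangent bundles of fake quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A fake quadric is a minimal surface of general type with the Betti numbers of $\PP^1\times\PP^1$. It was recently discovered that such a surface need not be a quotient of the bidisk, and can even have finite fundamental group. We show that the positivity predicted by uniformization largely survives. The cotangent bundle of a fake quadric is nef unless the surface contains a cuspidal elliptic curve, and it is ample for Szab\'o's fake quadrics with finite fundamental group. The proofs rest on a refinement of the Bogomolov--Miyaoka--Yau inequality for a surface with a field of directions along a curve. This refinement also gives an effective form of Miyaoka's theorem on cotangent bundles of surfaces of positive signature.
\end{abstract}

\maketitle

\subsection*{Introduction}

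The two largest values of $K^2$ for a minimal surface of general type with $p_g=0$ are $9$ and $8$. Surfaces with $K^2=9$ are ball quotients by Yau's theorem \cite{Yau}, and this is the basis of their classification \cite{PY,CS}. Surfaces with $K^2=8$ are called \defi{fake quadrics}. Many are quotients of the bidisk $\calH=\Htwo\times\Htwo$. The reducible quotients were classified by Bauer--Catanese--Grunewald \cite{BCG}, and Linowitz--Stover--Voight \cite{LSV} listed the commensurability classes that can contain an irreducible one.

It was long asked whether every fake quadric is uniformized by $\calH$ \cite[Question 2.11]{BCP}. This would have given a negative answer to Hirzebruch's question whether a fake quadric can be simply connected. However, Szab\'o \cite{Szabo1} has constructed a fake quadric that is not a quotient of $\calH$, and Borisov--Rito \cite{BR} and Szab\'o \cite{Szabo2} have found examples with finite fundamental group. One must therefore ask how much of the geometry of a bidisk quotient is forced by its Betti numbers.

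Algebraically, the nonpositive curvature of $\calH$ is expressed by the fact that the cotangent bundle of a compact quotient is nef. It is never ample, since on an \'etale cover it has a line summand of self-intersection zero. We prove that an arbitrary fake quadric comes very close to having the first property, and that some with finite fundamental group are in this sense \emph{more} negatively curved than bidisk quotients. A \defi{rational} or \defi{elliptic} curve will mean an irreducible curve of geometric genus $0$ or $1$, and a curve is \defi{cuspidal} if one of its local branches is singular.

\begin{thmmain}
Let $X$ be a fake quadric.
\begin{enumerate}
\item[\textup{(a)}] There is no rational curve on $X$, and $\Omega^1_X$ is nef if and only if there is no cuspidal elliptic curve on $X$.
\item[\textup{(b)}] If $X$ is one of the fake quadrics with finite fundamental group constructed in \cite{Szabo2}, then $\Omega^1_X$ is ample.
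\end{enumerate}
In particular, there is a smooth projective surface with $p_g=0$, fundamental group of order $875$, and ample cotangent bundle.
\end{thmmain}

Part (a) holds for every minimal surface of general type with $K^2\ge 9\chi-1$. To our knowledge, the only surfaces with $p_g=0$ previously known to have ample cotangent bundle are the fake projective planes. We do not settle Hirzebruch's question, and we do not know whether a fake quadric can contain a cuspidal elliptic curve.

The main tool is an inequality. Let $X$ be a minimal surface of general type with signature $\sigma\ge0$, let $D\subset X$ be a reduced curve with arbitrary singularities, and consider a quotient line bundle of $\Omega^1_X$ on the normalization of $D$, of degree $q\le0$. Such a quotient is a field of tangent directions along $D$. If this field is generically transverse to $D$, and $\sigma$ and $q$ are not both zero, we show in Theorem \ref{thm:transverse} that
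\[
K_X-D \text{ is big}\qquad\text{and}\qquad (K_X-D)^2\ge 9(\sigma-q).
\]
For $D=\emptyset$ this is the Bogomolov--Miyaoka--Yau inequality. On a fake quadric the left side is at most $8$, so $q$ cannot be negative. Ampleness depends on the excluded case $\sigma=q=0$. There we construct a unitary flat bundle on a branched cover, and use it to show that $X$ is a quotient of $\calH$.

The same method applies to all minimal surfaces of general type with positive signature. The curves on which $\Omega_X^1$ is not ample have total canonical degree at most $6(3c_2-c_1^2)$ (Theorem \ref{thm:effective}). On curves of large degree we obtain a lower bound for the degrees of all quotients of $\Omega^1_X$, which is sharp for ball quotients (Theorem \ref{thm:schwarz}).

\subsection*{Relation with previous work}

Miyaoka \cite{Miyaoka83} proved that the cotangent bundle of a minimal surface of general type with positive signature is ample on all but finitely many curves, and Lu--Yau \cite{LuYau} extended this circle of ideas to signature zero. Lemma \ref{lem:bidisk} is a form of their argument. It controls the surfaces in $\PP(\Omega^1_X)$, and our contribution concerns the curves.

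Lemma \ref{lem:miyaoka} is a reformulation of an inequality of Miyaoka \cite{Miyaoka84}. The idea of applying it to a bundle modified along a curve with a variable weight is also his \cite{Miyaoka08}; he used it to bound the canonical degree of a curve in terms of its genus. Proposition \ref{prop:tangent} is a variant of that result which keeps track of cusps. We have not found the inequality for transverse directions, or the analysis of its limiting case, in the literature.

The existence of the surfaces in part (b) of the Main Theorem and the calculation of their fundamental groups are due to Szab\'o, whose proof uses a computer. Simply connected surfaces with ample cotangent bundle and large invariants are well known and go back to Bogomolov; see \cite{Debarre}.

\subsection*{Contents}

Section \ref{sec:background} fixes notation and recalls two results on sheaves of differentials. In \S\ref{sec:marked} we attach a vector bundle to a curve with a field of directions. In \S\ref{sec:inequality} we prove the basic inequalities and apply them to surfaces of positive signature. The Main Theorem is proved in \S\ref{sec:fake}.

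\section{Background}\label{sec:background}

\subsection*{Numerical invariants}

Throughout, $X$ is a smooth minimal complex surface of general type, $K$ is its canonical class, $\chi=\chi(\calO_X)$, and $\Omega=\Omega^1_X$. Set
\[
\sigma=\frac{c_1^2-2c_2}{3}=K^2-8\chi,\qquad \delta=3c_2-c_1^2=4(9\chi-K^2).
\]
Thus $\sigma$ is the signature, and $\delta\ge0$ by the Bogomolov--Miyaoka--Yau inequality. A fake quadric has
\[
h^0(K)=h^0(\Omega)=0,\qquad K^2=8,\qquad \sigma=0,\qquad \delta=4.
\]
The \defi{discriminant} of a rank $2$ bundle $\calF$ on a surface is $\Delta(\calF)=4c_2(\calF)-c_1(\calF)^2$. It is unchanged on tensoring with a line bundle. We have
\begin{equation}\label{eq:invariants}
K^2=9\sigma+2\delta,\qquad \Delta(\Omega)=K^2-6\sigma .
\end{equation}

Let $\calC$ be the open convex cone of real divisor classes $L$ on $X$ with $L^2>0$ and $K\cdot L>0$. Its elements are big, and the classes on its boundary have square zero. If a big $\Q$-divisor $L$ on a smooth surface has Zariski decomposition $P+N$, then its volume is $\vol(L)=P^2\ge L^2$. Adding an effective divisor does not decrease the volume.

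\subsection*{Ample vector bundles}

Let $\xi$ be the tautological class on the bundle $p\colon\PP(\Omega)\to X$ of rank one quotients of $\Omega$. By definition, $\Omega$ is ample or nef when $\xi$ is. Let $C\subset X$ be an irreducible curve with normalization $\nu\colon\widetilde C\to X$. We say that $\Omega$ is ample or nef \defi{on $C$} if $\nu^*\Omega$ is. Then $\Omega$ is nef if and only if it is nef on every curve.

By Hartshorne \cite{Hartshorne}, a bundle on a smooth complex projective curve is ample (resp.\ nef) if and only if all its nonzero quotient bundles have positive (resp.\ nonnegative) degree. Since $\deg\nu^*\Omega=K\cdot C\ge0$, it suffices to test nefness on quotient line bundles. The same holds for ampleness when $K\cdot C>0$.

\begin{lemma}\label{lem:bidisk}
Suppose that $K$ is ample, that $\sigma=0$, and that the universal cover of $X$ is not $\calH$.
\begin{enumerate}
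\item[\textup{(a)}] If $m\ge1$ and $L\subset\Sym^m\Omega$ is an invertible subsheaf, then $K\cdot L<mK^2/2$.
\item[\textup{(b)}] If $\Omega$ is ample on every curve, then $\Omega$ is ample.
\end{enumerate}
\end{lemma}

\begin{proof}
The K\"ahler--Einstein metric on $X$ makes $\Sym^m\Omega$ a Hermitian--Einstein bundle of slope $mK^2/2$. If $K\cdot L\ge mK^2/2$, then $L$ is a parallel subbundle \cite[Ch.~V, \S8]{Kobayashi}. The restricted holonomy group then preserves the line spanned by a binary form of degree $m$. Being connected, it preserves the line spanned by each linear factor. By de Rham's theorem, the universal cover is a product of two complete curves, and the Einstein condition gives both of them constant negative curvature. This contradiction proves (a).

For (b) we apply the Nakai--Moishezon criterion to $\xi$. By hypothesis $\xi$ is positive on curves, and $\xi^3=c_1^2-c_2=K^2/2>0$. Let $T\subset\PP(\Omega)$ be an irreducible surface. If $T=p^{-1}(C)$, then $\xi^2\cdot T=K\cdot C>0$. Otherwise $T\sim m\xi-p^*L$ with $m\ge1$ and $L\subset\Sym^m\Omega$, and $\xi^2\cdot T=mK^2/2-K\cdot L>0$ by (a).
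\end{proof}

\subsection*{Sheaves of logarithmic differentials}

Let $Y$ be a smooth projective surface and $B\subset Y$ a simple normal crossing divisor, possibly empty. The Bogomolov--Sommese theorem \cite[Cor.~6.9]{EV} says that no invertible subsheaf of $\Omega^1_Y(\log B)$ is big. We include a proof of the following consequence, since we need it in this precise form.

\begin{lemma}[Miyaoka]\label{lem:miyaoka}
If $\calF\subset\Omega^1_Y(\log B)$ is a locally free subsheaf of rank $2$ with big determinant, then $3\Delta(\calF)\ge\vol(\det\calF)$.
\end{lemma}

\begin{proof}
Let $c=c_1(\calF)=P+N$ be the Zariski decomposition, and suppose that $3\Delta(\calF)<P^2$. For $m$ large and divisible, put $\calG=\Sym^m\calF\otimes\calO(-\frac m2c+\frac m6P)$. By Riemann--Roch,
\[
\chi(\calG)=\frac{m^3}{72}\bigl(P^2-3\Delta(\calF)\bigr)+O(m^2)>0 .
\]
By Serre duality, $\Sym^m\calF$ therefore contains one of the line bundles
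\[
L=\tfrac m2c-\tfrac m6P\qquad\text{or}\qquad L=\tfrac m2c+\tfrac m6P-K_Y .
\]
In either case $L\cdot P\ge mP^2/3$.

Pull everything back to a smooth generically finite cover of $Y$ on which the binary form defining $L$ splits into linear factors and the preimage of $B$ has simple normal crossings. This multiplies all intersection numbers by the degree of the cover, and we keep the same notation. The linear factors define saturated invertible subsheaves $M_1,\dots,M_m\subset\calF$, and $L\subset M_1\otimes\dots\otimes M_m$ by Gauss's lemma. One of them, say $M$, thus satisfies $M\cdot P\ge P^2/3$.

Since $M$ is not big, neither is $2M-N$. As $(2M-N)\cdot P>0$, it follows that $(2M-N)^2\le0$. Since $M$ is saturated, $c_2(\calF)\ge M\cdot(c-M)$. Hence
\[
\Delta(\calF)\ge-(2M-c)^2=-(2M-N)^2+4M\cdot P-P^2\ge P^2/3,
\]
a contradiction.
\end{proof}

\section{Marked curves and vector bundles}\label{sec:marked}

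\subsection*{Marked curves}

A \defi{marked curve} on $X$ is a reduced curve $D\subset X$, possibly reducible, together with an exact sequence
\[
0\to S\to\nu^*\Omega\to Q\to0
\]
on its normalization $\nu\colon\widetilde D\to X$, where $S$ and $Q$ are line bundles. Its numerical invariants are
\[
d=K\cdot D,\qquad q=\deg Q,\qquad \gamma=\deg\Omega^1_{\widetilde D},
\]
where degrees are summed over the components.

We call the marking \defi{tangent} if the composite $S\to\nu^*\Omega\to\Omega^1_{\widetilde D}$ is zero, and \defi{transverse} if it is nonzero on every component. A marking of an irreducible curve is one or the other. For a tangent marking, $Q$ is the image of $\nu^*\Omega$ in $\Omega^1_{\widetilde D}$, so
\begin{equation}\label{eq:tangentdeg}
q\le\gamma,
\end{equation}
with equality if and only if $D$ is not cuspidal. For a transverse marking, $S$ injects into $\Omega^1_{\widetilde D}$, so
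\begin{equation}\label{eq:transversedeg}
d-q\le\gamma .
\end{equation}
If equality holds here, then $S\to\Omega^1_{\widetilde D}$ is an isomorphism, and again $D$ is not cuspidal.

Let $\pi\colon X'\to X$ be obtained by blowing up singular points of $D$ and of its strict transforms until the strict transform $D'$ is smooth. Then $D'=\widetilde D$. Write $\pi^*D=D'+\sum m_jE_j$, where the $E_j$ are the total transforms of the exceptional curves and all $m_j\ge2$. Adjunction gives $\gamma=D^2+d-\sum m_j(m_j-1)$. Since $m_j^2\le2m_j(m_j-1)$, we find that
\begin{equation}\label{eq:b}
-(D')^2=\sum m_j^2-D^2\le D^2+2(d-\gamma),
\end{equation}
with equality if and only if every $m_j$ is $2$.

\subsection*{Modifying the cotangent bundle}

Fix a rational number $\alpha$ with $0<\alpha<1$. Choose a generically finite surjective morphism $f\colon Y\to X'$ from a smooth projective surface, with $\rho=\pi\circ f$, such that
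\[
Z=\alpha f^*D'
\]
is an integral divisor and $B=\rho^{-1}(D)_{\mathrm{red}}$ has simple normal crossings. To construct $Y$, adjoin to $\C(X)$ suitable roots of local equations for $D'$ on a finite open cover of $X'$, normalize, and resolve. In the same way we can make the pullbacks of finitely many other $\Q$-divisors on $X'$ integral.

The scheme $Z$ maps to $D'$, so $f^*Q$ is a line bundle on $Z$. Define
\[
\calF=\ker\bigl(\rho^*\Omega\to f^*Q|_Z\bigr)\subset\rho^*\Omega\subset\Omega^1_Y .
\]
Let $z$ be a local equation for $D'$, and let $\eta,\theta$ be a local frame of $\pi^*\Omega$ such that $\eta$ spans $S$ along $D'$. Then $\calF$ is locally free with frame
\begin{equation}\label{eq:frame}
\eta,\quad z^\alpha\theta .
\end{equation}
Here and below, $z^\alpha$ denotes a local equation on $Y$ for $\alpha$ times the divisor of $z$.

The formulas for an elementary modification give
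\[
c_1(\calF)=\rho^*K-Z,\qquad c_2(\calF)=c_2(\rho^*\Omega)-\rho^*K\cdot Z+\deg(f^*Q|_Z).
\]
Therefore $\Delta(\calF)=(\deg f)\Delta_\alpha$, where
\begin{equation}\label{eq:Delta}
\Delta_\alpha=K^2-6\sigma-2\alpha d+4\alpha q-\alpha^2(D')^2 .
\end{equation}
We use \eqref{eq:Delta} to define $\Delta_\alpha$ for all real $\alpha$.

\section{Generalizing the inequality of Bogomolov, Miyaoka, and Yau}\label{sec:inequality}

We retain the notation of \S\ref{sec:marked}. The last term of \eqref{eq:Delta} can be large when $D$ is very singular. For a transverse marking, \eqref{eq:transversedeg} bounds the genus of $D$ from below, and this controls the singularities just well enough to complete a square.

\begin{proposition}\label{prop:transverse}
Let $D$ be a curve with a transverse marking. If $0\le\alpha\le1$ and $K-\alpha D$ lies in the closure of $\calC$, then
\begin{equation}\label{eq:sandwich}
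\tfrac13(K-\alpha D)^2\le\Delta_\alpha\le(K-\alpha D)^2-6\sigma+2\alpha(2+\alpha)q .
\end{equation}
In particular,
\begin{equation}\label{eq:transverse}
(K-\alpha D)^2\ge9\sigma-3\alpha(2+\alpha)q .
\end{equation}
If $\alpha>0$ and the second inequality in \eqref{eq:sandwich} is an equality, then every singular point of $D$ is a double point with two smooth branches.
\end{proposition}

\begin{proof}
By continuity and convexity, it suffices to prove the first inequality for rational $\alpha\in(0,1)$ with $K-\alpha D\in\calC$. Then $\det\calF$ is the sum of the big class $\rho^*(K-\alpha D)$ and an effective $\Q$-divisor. Its volume is thus at least $(\deg f)(K-\alpha D)^2$, and Lemma \ref{lem:miyaoka} applies.

By \eqref{eq:transversedeg} and \eqref{eq:b} we have $-(D')^2\le D^2+2q$. Substituting this in \eqref{eq:Delta} gives the second inequality. Equality with $\alpha>0$ forces equality in both \eqref{eq:transversedeg} and \eqref{eq:b}, which proves the last assertion.
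\end{proof}

\begin{theorem}\label{thm:transverse}
Suppose that $\sigma\ge0$, and let $D$ be a curve with a transverse marking such that $q\le0$ and $\sigma-q>0$. Then $K-D\in\calC$ and
\[
(K-D)^2\ge9(\sigma-q).
\]
\end{theorem}

\begin{proof}
The right side of \eqref{eq:transverse} is positive for $0<\alpha\le1$. Hence the segment from $K$ to $K-D$ never meets the boundary of $\calC$, and we may take $\alpha=1$.
\end{proof}

\begin{example}\label{ex:sharp}
Let $X\to V$ be a double cover of a smooth compact ball quotient, with smooth ramification curve $D$. Then $\Omega|_D=\Omega^1_D\oplus\calO_D(-D)$, and the second summand gives a transverse marking with $q=-D^2$. We have $(K-D)^2=2K_V^2=18\sigma(V)$ and $\sigma=2\sigma(V)-D^2$. Thus $(K-D)^2=9(\sigma-q)$, and Theorem \ref{thm:transverse} is sharp.
\end{example}

For a tangent marking we instead use the fact that a twist of $\calF$ consists of logarithmic forms.

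\begin{proposition}\label{prop:tangent}
Let $D$ be a curve with the tangent marking. For $0\le\alpha\le1$,
\begin{equation}\label{eq:tangent}
\delta-2\alpha d+3\alpha q+\alpha^2(D^2+2d-2\gamma)\ge0 .
\end{equation}
Consequently,
\begin{equation}\label{eq:tangent2}
\delta-2\alpha d+\alpha(3-2\alpha)q+\alpha^2\Bigl(\frac{d^2}{K^2}+2d\Bigr)\ge0 .
\end{equation}
Both inequalities are strict if $D$ is singular and $\alpha\in(0,1)$ is rational.
\end{proposition}

\begin{proof}
We may assume that $\alpha\in(0,1)$ is rational. In \eqref{eq:frame}, the form $\eta$ restricts to zero on $D'$, so $\eta/z$ is a section of $\Omega^1_{X'}(\log D')$. The sheaf $\calF(Z)$ has frame $z^{-\alpha}\eta,\theta$, and is therefore contained in $\Omega^1_Y(\log B)$. Its determinant is the big class $f^*(\pi^*K+\alpha D')$. Lemma \ref{lem:miyaoka} gives
\begin{equation}\label{eq:tangent0}
3\Delta_\alpha\ge(\pi^*K+\alpha D')^2 .
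\end{equation}
By \eqref{eq:invariants} and \eqref{eq:Delta}, this says that $\delta-2\alpha d+3\alpha q-\alpha^2(D')^2\ge0$. Now \eqref{eq:tangent} follows from \eqref{eq:b}, and \eqref{eq:tangent2} follows from \eqref{eq:tangentdeg} and the Hodge index theorem.

Suppose that $D$ is singular, and let $E_1$ come from the first blowup. In a chart with coordinates $x,v$, where $y=xv$, we have $dx=x\frac{dx}x$ and $dy=x(v\frac{dx}x+dv)$. Thus every section of $\rho^*\Omega$ vanishes along $f^*E_1$ as a section of $\Omega^1_Y(\log B)$. In the same sense $\eta$ also vanishes along $f^*D'$, and hence along $\alpha f^*D'+(1-\alpha)f^*E_1$. It follows that
\[
\calF(Z+\beta f^*E_1)\subset\Omega^1_Y(\log B)
\]
for rational $\beta$ with $0<\beta\le1-\alpha$, once $Y$ is chosen so that $\beta f^*E_1$ is integral. Using this sheaf adds $4\alpha\beta m_1-4\beta^2$ to the right side of \eqref{eq:tangent0}, and this is positive for small $\beta$.
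\end{proof}

\subsection*{Surfaces of positive signature}

We first make Miyaoka's finiteness theorem effective.

\begin{theorem}\label{thm:effective}
If $\sigma>0$, then the irreducible curves $C\subset X$ on which $\Omega$ is not ample satisfy
\[
\sum_C K\cdot C\le6(3c_2-c_1^2).
\]
\end{theorem}

\begin{proof}
Take finitely many such curves with $K\cdot C>0$, and mark each by a quotient of nonpositive degree.

First let $D$ be the union of those whose marking is transverse. By Theorem \ref{thm:transverse} and the Hodge index theorem,
\[
K^2-d\ge\sqrt{K^2\,(K-D)^2}\ge\sqrt{9\sigma K^2}\ge9\sigma .
\]
Hence $d\le2\delta$ by \eqref{eq:invariants}.

Now let $D$ be the union of the others. We claim that $d\le4\delta$. We may drop the term involving $q$ from \eqref{eq:tangent2}. If $\delta=0$, the claim follows on letting $\alpha\to0$. If $d>4\delta>0$, take $\alpha=\delta/d$. Since $K^2\ge2\delta$, we get the contradiction
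\[
0\le-\delta+\frac{\delta^2}{K^2}+\frac{2\delta^2}{d}<0 . \qedhere
\]
\end{proof}

The linear dependence on $\delta$ cannot be improved. In Example \ref{ex:sharp}, take $V$ to be fibered over a curve, and take a double base change branched at many points with smooth fibers. Then $q=0$ and $K\cdot D=\delta$.

\begin{theorem}\label{thm:schwarz}
Suppose that $\sigma>0$ and
\[
0<\eps<\frac13\Biggl(1-\sqrt{\frac{2(3c_2-c_1^2)}{c_1^2}}\Biggr).
\]
There is a constant $d_0$, depending only on $\eps$, $c_1^2$, and $c_2$, such that on every irreducible curve $C$ with $K\cdot C\ge d_0$, every quotient line bundle of $\nu^*\Omega$ has degree greater than $\eps K\cdot C$.
\end{theorem}

\begin{proof}
Put $s=\sqrt{2\delta/K^2}$ and $u=1-3\eps$, so that $0\le s<u<1$ and $9\sigma=(1-s^2)K^2$. Suppose that $C$ has a marking with $d\ge K^2$ and $q\le\eps d$, and let $\alpha=uK^2/d$.

If the marking is transverse, let $\alpha'$ be the largest number in $[0,\alpha]$ for which $K-\alpha'C$ lies in the closure of $\calC$. Then $(K-\alpha'C)^2\le(1-u)^2K^2$: the left side is zero if $\alpha'<\alpha$, and otherwise this is the Hodge index theorem. Applying \eqref{eq:transverse} at $\alpha'$, we obtain
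\[
1-s^2\le(1-u)^2+3u(2+\alpha)\eps=1-u^2+3u\alpha\eps .
\]
If the marking is tangent, then \eqref{eq:tangent2} gives
\[
0\le\tfrac12s^2-2u+3u\eps+u^2+2u\alpha=\tfrac12s^2-u+2u\alpha .
\]
Both inequalities fail for small $\alpha$, that is, for large $d$.
\end{proof}

For a ball quotient the bound on $\eps$ is $1/3$. This is optimal when there are infinitely many totally geodesic curves, because on such a curve $C$ the conormal bundle is a summand of $\nu^*\Omega$ of degree $\frac13K\cdot C$.

\section{Positivity on fake quadrics}\label{sec:fake}

\subsection*{Nefness}

We prove part (a) of the Main Theorem in the following form.

\begin{theorem}\label{thm:nef}
Suppose that $K^2\ge9\chi-1$. Then $X$ contains no rational curve, and the irreducible curves on which $\Omega$ is not nef are exactly the cuspidal elliptic curves.
\end{theorem}

The hypothesis implies that $\delta\le4$, $\sigma\ge0$, and $K^2\ge8$. We begin with rational curves, for which we use two known results.

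The first is Miyaoka's inequality \cite[Thm.~1.3]{Miyaoka08}: for an irreducible curve $C$ of geometric genus $g$, with $d=K\cdot C$, and for $0\le\alpha\le1$,
\begin{equation}\label{eq:orbibundle}
\tfrac12\alpha^2(C^2+3d-6g+6)-2\alpha(d-3g+3)+\delta\ge0 .
\end{equation}
The second is a special case of the theorem of Kobayashi--Nakamura--Sakai \cite{KNS}. Let $V$ be a normal projective surface with $K_V$ ample, whose singular points are all log canonical but not log terminal. If $K_V^2=3e(V_{\mathrm{reg}})$, where $e$ is the topological Euler characteristic, then $V_{\mathrm{reg}}$ is a ball quotient of finite volume.

\begin{lemma}\label{lem:rational}
If $K^2\ge9\chi-1$, then $X$ contains no rational curve.
\end{lemma}

\begin{proof}
Let $C$ be a rational curve, and suppose first that it is singular. Then $C^2+d\ge0$, so we may take $\alpha=2(d+3)/(C^2+3d+6)$ in \eqref{eq:orbibundle}. With the Hodge index theorem this gives
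\[
d^2\le2C^2+3,\qquad C^2\le d^2/8 .
\]
Hence $d\le1$. A curve with $d=0$ is smooth, so $d=1$, and then $C^2=-1$ by parity. Thus $C$ has arithmetic genus one.

In all cases, then, $C$ is smooth, or else $d=1$, $C^2=-1$, and $C$ has one ordinary cusp or one node. Let $\calF=\Omega^1_Y(\log B)$, where $(Y,B)$ is the minimal log resolution of $(X,C)$. Its determinant has volume at least $K^2$, and $c_2(\calF)=e(X\setminus C)$. Its invariants are as follows.
\[
\begin{array}{c|ccc}
C & c_1(\calF)^2 & c_2(\calF) & 3\Delta(\calF)\\
\hline
\rule{0pt}{2.5ex}
\text{smooth} & K^2+d-2 & c_2-2 & K^2+4\delta-18-3d\\
\text{cuspidal} & K^2 & c_2-2 & K^2+4\delta-24\\
\text{nodal} & K^2+1 & c_2-1 & K^2+4\delta-15
\end{array}
\]
Lemma \ref{lem:miyaoka} excludes the first two rows and forces $\delta=4$ in the third.

In the nodal case we thus have $(K+C)^2=3e(X\setminus C)$. The class $K+C$ is nef and big. Since smooth rational curves have been excluded, it is positive on every curve other than $C$. Contracting $C$ therefore gives a surface to which \cite{KNS} applies, and $X\setminus C$ is a ball quotient of finite volume. Its end then has virtually nilpotent fundamental group. But the boundary of a regular neighborhood of $C$ is a torus bundle over the circle with hyperbolic monodromy, a contradiction.
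\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nef}]
Let $C$ be an irreducible curve with a marking such that $q\le-1$. If the marking is transverse, then Theorem \ref{thm:transverse} gives $0<K\cdot(K-C)\le K^2$ and, with the Hodge index theorem,
\[
9\sigma+9\le(K-C)^2\le K^2=9\sigma+2\delta\le9\sigma+8 .
\]
So the marking is tangent.

Suppose that $C$ has geometric genus at least $2$, so that $\gamma\ge2$. Then \eqref{eq:tangent} gives
\[
4-(2d+3)\alpha+\alpha^2\Bigl(\frac{d^2}8+2d-4\Bigr)\ge0\qquad(0\le\alpha\le1).
\]
If $d\le4$, the value at $\alpha=1$ is $d^2/8-3<0$. If $d>4$, the value at $\alpha=4/d$ is $-2(d^2-10d+32)/d^2<0$. Hence $C$ is elliptic, by Lemma \ref{lem:rational}. Finally, by \eqref{eq:tangentdeg}, the tangent marking of an elliptic curve has $q<0$ if and only if the curve is cuspidal.
\end{proof}

\subsection*{Ampleness}

We now turn to the limiting case $\sigma=q=0$.

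\begin{theorem}\label{thm:ample}
Let $X$ be a fake quadric. Suppose that there is a subgroup $G\le\Aut(X)$ such that every $G$-invariant divisor on $X$ is linearly equivalent to an integer multiple of $K$. Then either the universal cover of $X$ is $\calH$, or $\Omega$ is ample.
\end{theorem}

\begin{proof}
The group $G$ is finite, and $K$ is ample by Lemma \ref{lem:rational}. We first note that
\begin{equation}\label{eq:negative}
K\cdot L<0\quad\text{for every $G$-stable invertible subsheaf } L\subset\Omega .
\end{equation}
Indeed, $L$ has a nonzero invariant rational section by Hilbert's Theorem 90, so $L\sim nK$ for some $n\in\Z$. The Bogomolov--Sommese theorem gives $n\le0$, and $n\ne0$ because $h^0(\Omega)=0$.

Assume that the universal cover is not $\calH$ and that $\Omega$ is not ample. By Lemma \ref{lem:bidisk}(b), there is an irreducible curve $C$ on which $\nu^*\Omega$ has a quotient line bundle of nonpositive degree. This quotient is unique, since $\deg\nu^*\Omega>0$. The union $D$ of the $G$-translates of $C$ therefore has a $G$-invariant marking with $q\le0$, which is either tangent or transverse. By hypothesis $D\sim tK$ for some integer $t$, and $t\ge2$ because $h^0(K)=0$. Thus $d=8t$ and $D^2=8t^2$.

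Suppose that the marking is tangent. Then $D$ is singular, as otherwise $q=\gamma=D^2+d>0$. The strict form of \eqref{eq:tangent2} with $\alpha=1/(2t)$ gives $4/t-2>0$, which is false.

So the marking is transverse. Put $\alpha=1/t$, so that $0<\alpha<1$ and $K-\alpha D\equiv0$. Then \eqref{eq:sandwich} reads
\[
0\le\Delta_\alpha\le2\alpha(2+\alpha)q\le0 .
\]
Hence $\Delta_\alpha=0$, and every singular point of $D$ is a double point with two smooth branches. In particular $\pi^*D=D'+2\sum E_j$.

The action of $G$ lifts to $X'$. By taking a Galois closure and an equivariant resolution, we choose $Y$ as in \S\ref{sec:marked} so that $\C(Y)$ is Galois over $\C(X)^G$, the Galois group $\Gamma$ acts on $Y$, and every $\alpha f^*E_j$ is integral. The bundle
\[
\calE=\calF\Bigl(-\alpha\sum f^*E_j\Bigr)\subset\rho^*\Omega
\]
is $\Gamma$-stable. It has $c_1(\calE)=\rho^*(K-\alpha D)\equiv0$, and so $c_2(\calE)=0$. We derive a contradiction in four steps.

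\smallskip
\emph{Step 1: $\calE$ is unitary flat.}
Let $H$ be a $\Gamma$-invariant ample class on $Y$, and suppose that $\calE$ is not polystable with respect to $H$. Then $\calE$ has a unique saturated invertible subsheaf $M$ with $M\cdot H\ge0$, and $M$ is $\Gamma$-stable. Since $0=c_2(\calE)\ge-M^2$, the Hodge index theorem gives $M\cdot\rho^*K\ge0$.

By Galois descent, $M$ agrees generically with $\rho^*L$ for a $G$-stable saturated invertible subsheaf $L\subset\Omega$. Outside finitely many points of $X$, the sheaf $L$ is a subbundle, and so $M\subset\rho^*L$ away from the fibers over these points. Thus $K\cdot L\ge0$, contrary to \eqref{eq:negative}. Hence $\calE$ is polystable. By Donaldson's theorem \cite{Donaldson}, a polystable bundle on a projective surface with numerically trivial Chern classes carries a compatible flat unitary connection.

\smallskip
\emph{Step 2: local frames.}
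Let $x$ be a singular point of $D$, with analytic branches $z_1=0$ and $z_2=0$. We claim that the two lines in the fiber $\Omega_x$ defined by $S$ on these branches are distinct.

The last exceptional curve over $x$ meets $D'$ transversally in two points, one on each branch. Let $R\subset B$ be a component dominating this exceptional curve. Then $\calF|_R$ is the kernel of
\[
\Omega_x\otimes\calO_R\to f^*Q|_{Z\cap R},
\]
and has degree $-Z\cdot R<0$. If the two lines were equal, a vector spanning them would give a nonzero section of $\calF|_R$. This is impossible, since $\calF|_R$ is a twist of a unitary flat bundle and hence semistable.

We can therefore choose a frame $\eta_1,\eta_2$ of $\Omega$ near $x$ such that $\eta_i$ spans $S$ along $z_i=0$. Each branch passes with multiplicity one through every center of $\pi$ over $x$. It follows from \eqref{eq:frame} that over a neighborhood of $x$ the bundle $\calE$ has frame
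\begin{equation}\label{eq:frame2}
z_2^\alpha\eta_1,\quad z_1^\alpha\eta_2 .
\end{equation}
Over a smooth point of $D$ we have the same description, with $z_2$ a unit.

\smallskip
\emph{Step 3: a flat line bundle in $\Sym^2\calE$.}
Near a smooth point of $D$, any two choices of the frame $\eta,\theta$ in \eqref{eq:frame} are related by
\[
\eta'=u\eta+zv\theta,\qquad\theta'=u'\theta+w\eta,
\]
with $u$ and $u'$ units. The matrix relating the corresponding frames of $\calE$ has off-diagonal entries $z^{1-\alpha}v$ and $z^\alpha w$. Both vanish on $B$. Hence the transition matrices of $\calE|_B$ in the frames \eqref{eq:frame2} are diagonal or antidiagonal. The products $(z_1z_2)^\alpha\eta_1\eta_2$ therefore span a line subbundle $\Lambda_B\subset\Sym^2\calE|_B$, and $\Lambda_B^{\otimes2}\cong(\det\calE)^{\otimes2}|_B$.

Thus $\Lambda_B$ has degree zero on every component of $B$. A subbundle of degree zero in a unitary flat bundle on a compact curve is parallel, so $\Lambda_B$ is a local subsystem on $B$.

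Since $D$ is ample, $B$ is the preimage of a hyperplane under a morphism from $Y$ to projective space with two-dimensional image. By the Lefschetz theorem of Fulton--Lazarsfeld \cite[Thm.~2.1]{FL}, such a preimage is connected and $\pi_1(B)\to\pi_1(Y)$ is surjective. So $\Lambda_B$ extends to a flat line subbundle $\Lambda\subset\Sym^2\calE$. This subbundle is determined by any one of its fibers, and over the smooth points of $D$ these were defined canonically. Since $\Gamma$ preserves the unique flat unitary connection on $\calE$, it preserves $\Lambda$.

\smallskip
\emph{Step 4: descent to $X$.}
As in Step 1, there is a saturated invertible subsheaf $L\subset\Sym^2\Omega$ such that $\Lambda\subset\rho^*L$ away from the fibers over finitely many points of $X$. We compute the order of vanishing of this inclusion along a component $R$ of $B$ that dominates a component of $D$.

Near a general point of $\rho(R)$, let $\omega=a\eta^2+b\eta\theta+c\theta^2$ generate $L$, and let $h\omega$ generate $\Lambda$ at a general point of $R$. Let $v$ be the valuation along $R$, normalized by $v(z)=1$. By the definition of $\Lambda_B$, the coefficient $hbz^{-\alpha}$ of $z^\alpha\eta\theta$ in $h\omega$ is a unit. Thus
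\[
v(h)+v(b)=\alpha<1 .
\]
Here $v(h)\ge0$, and $v(b)$ is a nonnegative integer because $b$ is a function on $X$. Hence $v(h)=\alpha$.

It follows that $\Lambda\subset\rho^*L\otimes\calO(-\alpha\rho^*D)$ away from the fibers over finitely many points of $X$. Intersecting with $\rho^*K$ and using $\Lambda\equiv0$, we get
\[
K\cdot L\ge\alpha K\cdot D=K^2 .
\]
This contradicts Lemma \ref{lem:bidisk}(a) with $m=2$.
\end{proof}

\subsection*{Fake quadrics with finite fundamental group}

We recall what we need from Szab\'o \cite[Thm.~1.1, Prop.~3.4, and \S6.11]{Szabo2}. There are simply connected minimal surfaces of general type with $p_g=0$ and $K^2=1$ whose canonical model $W$ has singularities $2A_3+2A_1$. The group $G=H_1(W_{\mathrm{reg}},\Z)$ has order $8$, and the normalization $X$ of $W$ in the maximal abelian cover of $W_{\mathrm{reg}}$ is a fake quadric. For five of his surfaces $W$, the group $\pi_1(X)$ is finite; the orders that occur are $875$, $91125$, and $1966080$.

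\begin{proof}[Proof of the Main Theorem]
Part (a) is a special case of Theorem \ref{thm:nef}. For (b), let $X\to W$ be as above, with $\pi_1(X)$ finite. We verify the hypothesis of Theorem \ref{thm:ample}.

The minimal resolution of $W$ has second Betti number $9$ and contains eight exceptional curves, so $W$ has Picard number one. The divisor $K_W$ is Cartier, has square $1$, and pulls back to $K$. Since $X\to W$ is \'etale outside finitely many points, every $G$-invariant divisor on $X$ is the pullback of a Weil divisor $A$ on $W$.

The number $n=K_W\cdot A$ is an integer, and the $\Q$-Cartier divisor $A-nK_W$ is numerically trivial. Since $H^1(\calO_W)=0$, it defines a torsion line bundle on $W_{\mathrm{reg}}$. This bundle becomes trivial on a cyclic \'etale cover of $W_{\mathrm{reg}}$, and hence on the maximal abelian cover. The pullback of $A$ is therefore linearly equivalent to $nK$.

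The universal cover of $X$ is compact, so Theorem \ref{thm:ample} shows that $\Omega$ is ample.
\end{proof}

\begin{rmk}
The finiteness of $\pi_1(X)$ was used only in the last sentence. For every surface $W$ as above, the fake quadric $X$ either is a quotient of $\calH$ or has ample cotangent bundle. The argument does not apply to the surface of Borisov--Rito \cite{BR}, which covers a surface $W$ that is not simply connected.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BCG} I.~Bauer, F.~Catanese, and F.~Grunewald, \emph{The classification of surfaces with $p_g=q=0$ isogenous to a product of curves}, Pure Appl. Math. Q. \textbf{4} (2008), 547--586.

\bibitem{BCP} I.~Bauer, F.~Catanese, and R.~Pignatelli, \emph{Surfaces of general type with geometric genus zero: a survey}, arXiv:1004.2583.

\bibitem{BR} L.~Borisov and C.~Rito, \emph{A fake quadric with finite fundamental group}, arXiv:2612.40986.

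\bibitem{CS} D.~Cartwright and T.~Steger, \emph{Enumeration of the 50 fake projective planes}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 11--13.

\bibitem{Debarre} O.~Debarre, \emph{Varieties with ample cotangent bundle}, Compos. Math. \textbf{141} (2005), 1445--1459.

\bibitem{Donaldson} S.~K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. \textbf{50} (1985), 1--26.

\bibitem{EV} H.~Esnault and E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar 20, Birkh\"auser, 1992.

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, \emph{Connectivity and its applications in algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981, 26--92.

\bibitem{Hartshorne} R.~Hartshorne, \emph{Ample vector bundles on curves}, Nagoya Math. J. \textbf{43} (1971), 73--89.

\bibitem{KNS} R.~Kobayashi, S.~Nakamura, and F.~Sakai, \emph{A numerical characterization of ball quotients for normal surfaces with branch loci}, Proc. Japan Acad. Ser. A \textbf{65} (1989), 238--241.

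\bibitem{Kobayashi} S.~Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{LSV} B.~Linowitz, M.~Stover, and J.~Voight, \emph{Commensurability classes of fake quadrics}, Selecta Math. \textbf{25} (2019); arXiv:1504.04642.

\bibitem{LuYau} S.~S.-Y. Lu and S.-T. Yau, \emph{Holomorphic curves in surfaces of general type}, Proc. Natl. Acad. Sci. USA \textbf{87} (1990), 80--82.

\bibitem{Miyaoka83} Y.~Miyaoka, \emph{Algebraic surfaces with positive indices}, Classification of algebraic and analytic manifolds, Progr. Math. 39, Birkh\"auser, 1983, 281--301.

\bibitem{Miyaoka84} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. \textbf{268} (1984), 159--171.

\bibitem{Miyaoka08} Y.~Miyaoka, \emph{The orbibundle Miyaoka--Yau--Sakai inequality and an effective Bogomolov--McQuillan theorem}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 403--417.

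\bibitem{PY} G.~Prasad and S.-K. Yeung, \emph{Fake projective planes}, Invent. Math. \textbf{168} (2007), 321--370.

\bibitem{Szabo1} Z.~Szab\'o, \emph{A fake quadric that is not a bidisk quotient}, arXiv:2611.33669.

\bibitem{Szabo2} Z.~Szab\'o, \emph{Three minimal surfaces with $p_g=0$ and $(K^2,|\pi_1|)=(8,875),(6,1),(5,1)$}, arXiv:2612.39521.

\bibitem{Yau} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Natl. Acad. Sci. USA \textbf{74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
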